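\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{pro}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^d}
\newcommand{\G}{\mathbb G}
\newcommand{\sph}{\mathbb S^{d-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ave}[1]{\left\langle #1\right\rangle}
\newcommand{\Div}{\mathrm{div}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\fin}{f^{\mathrm{in}}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}

\begin{document}

\title{The Toner--Tu limit for self-propelled particles\\ at the onset of alignment}
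\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the kinetic Vicsek equation, with local relaxation toward the mean velocity, when the noise is close to its critical value. In the parabolic scaling we prove that its solutions are described by the Toner--Tu equations of flocking, with explicit coefficients. The limit is global in time and holds in any dimension, along subsequences. The initial data need not be close to equilibrium: a bound on the entropy is enough. In general the limit is the compressible Toner--Tu system averaged along its sound waves, and for well prepared data it is the incompressible Toner--Tu equation. We also establish the phase transition for spatially inhomogeneous data of any size. Every solution becomes isotropic at and above the critical noise, and in a box of side $L$ every solution converges to a homogeneous equilibrium in a window of size $L^{-2}$ below it. The analysis rests on an entropy inequality at the critical noise, with quartic dissipation in the mean velocity.
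\end{abstract}

\section{Introduction}

Large groups of birds, fish or bacteria can move in a common direction although each individual reacts only to its neighbors. In the model of Vicsek et al.\ \cite{V}, particles travel at constant speed, turn toward the mean velocity of their neighbors, and undergo angular noise. We consider its kinetic version. Let $f(t,x,\omega)\ge0$ be the density of particles with position $x$ and velocity $\omega\in\sph$, $d\ge2$. We write $\ave{\cdot}$ for the integral against the uniform probability on $\sph$, and $P=I_d-\omega\otimes\omega$. The equation is
\begin{equation}\label{Vicsek}
\partial_tf+\omega\cdot\nabla_xf=Q(f):=\Div_\omega\{\sigma\nabla_\omega f-fPu\},\qquad
\rho=\ave f,\quad j=\ave{\omega f},\quad u=\frac j\rho ,
\end{equation}
where $\sigma>0$ measures the noise. It is the fixed speed reduction of the Cucker--Smale model with strong self-propulsion and friction, see Bostan and Carrillo \cite{BC13} and \cite[(1.4)]{BC17}.

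The equilibria of $Q$ are the von Mises--Fisher distributions $\rho M_y$, where
\begin{equation}\label{VMF}
M_y(\omega)=\frac{e^{\omega\cdot y/\sigma}}{\ave{e^{\omega\cdot y/\sigma}}},\qquad
\Lambda(l)=\log\ave{e^{l\omega_1}},\qquad\lambda=\Lambda',
\end{equation}
and $y\in\R^d$ satisfies $\lambda(|y|/\sigma)=|y|$. If $\sigma\ge1/d$, this forces $y=0$. If $\sigma<1/d$, there is also a sphere of flocks $|y|=y_*>0$, cf.\ \cite{FL,BC17}. In the latter case the large scale dynamics are modeled by the Self-Organized Hydrodynamics of Degond and Motsch \cite{DM}, see \cite{DFL,BC17}, and \cite{JXZ} for a convergence result. This description degenerates at the threshold. For $\sigma=1/d$ an additional collision invariant appears \cite[Proposition 3.1]{BC17}, while the fluid model of \cite{BC17} reduces to $\partial_t\rho=0$.

The onset of collective motion is described in physics by the equations of Toner and Tu \cite{TT}, which combine Navier--Stokes and Ginzburg--Landau terms. They were proposed on symmetry grounds. They were later obtained from kinetic models by a formal truncation of the moment hierarchy, by Bertin, Droz and Gr\'egoire \cite{BDG}; see \cite{FMMT} for a Fokker--Planck model and \cite{PNBCG} for interactions normalized by the density. The incompressible version is studied in \cite{CTL}, and we refer to \cite{GKPP,ACIT} for the mathematical theory. To our knowledge, no Toner--Tu system has been rigorously derived from a kinetic equation of Vicsek type, even for short times. As for the phase transition, it is well understood for spatially homogeneous solutions \cite{FL,DFL}. The closest inhomogeneous results we know are those of Merino-Aceituno, Schmeiser and Winter \cite{MSW} and of Bouin and Frouvelle \cite{BF}. They concern small perturbations of an equilibrium, in models where the alignment is driven by $j$ instead of $u$.

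Our purpose is to treat both questions for \eqref{Vicsek} with large data. We take a periodic box of side $L=1/\eps$, $0<\eps\le1$, and the time unit $L^2$. On $\T=\R^d/\mathbb Z^d$ the equation becomes
\begin{equation}\label{Scaled}
\eps^2\partial_tf+\eps\,\omega\cdot\nabla_xf=Q(f),\qquad f(0)=\fin,\qquad
\sigma=\frac1d-\frac{a\eps^2}{d-1}.
\end{equation}
The parameter $a\in\R$ is the rescaled distance to the threshold.

\begin{pro}\label{Cauchy}
For any smooth positive $\fin$ on $\T\times\sph$, the problem \eqref{Scaled} has a unique global smooth positive solution.
\end{pro}

By a solution we always mean one of these, normalized by $\int\rho\dd x=1$. None of our uniform estimates involves the regularity or the pointwise bounds of $\fin$.

Let us identify the limit formally. The linearization of $Q$ at $f=1$ acts on the functions $\omega_i$ as multiplication by $a\eps^2$. We therefore expect that
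\[
f=1+\eps\,(n+d\,\omega\cdot v)+O(\eps^2).
\]
Denote by $N^\circ$ the traceless symmetric part of a matrix $N$. The moment equations \eqref{M0}--\eqref{M2} below give, at leading order, $\ave{(\omega\otimes\omega)^\circ f}=\eps^2\Sigma(v)$ and
\begin{equation}\label{TT}
\partial_tn+\frac{\Div\, v}{\eps}=0,\qquad
\partial_tv+\frac{\nabla n}{d\eps}+\Div\,\Sigma(v)+\Sigma(v)v=av,\qquad
\Sigma(v):=\frac{(d\,v\otimes v-\nabla v)^\circ}{d+2}.
\end{equation}
This is the compressible Toner--Tu system, since
\begin{align*}
(d+2)\{\Div\,\Sigma(v)+\Sigma(v)v\}={}&\Big(d-\frac12\Big)(v\cdot\nabla)v+\Big(d+\frac1d\Big)v\,\Div\,v-\frac54\nabla|v|^2\\
&-\frac12\Delta v-\frac{d-2}{2d}\nabla\Div\,v+(d-1)|v|^2v .
\end{align*}

The system \eqref{TT} contains a fast time $\tau=t/\eps$, which we remove by averaging, as in \cite{Sch,LM}. Let $S(\tau)$ be the group of the acoustic system
\[
\partial_\tau n+\Div\,v=0,\qquad\partial_\tau v+\frac1d\nabla n=0 .
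\]
It is unitary for $\|(n,v)\|^2=\int(n^2/d+|v|^2)\dd x$, and on the corresponding Sobolev spaces. On the Fourier mode $k\in2\pi\mathbb Z^d$ its eigenvalues are $1$ and $e^{\pm i\tau|k|/\sqrt d}$. Let $\G$ be the closure of the curve $g(\tau)=(e^{i\tau|k|/\sqrt d})_k$ in the product of unit circles. It is a compact group, with Haar probability $\mathrm dg$, and $S$ extends to a strongly continuous unitary representation $S(g)$ of $\G$. The Stone--Weierstrass theorem and the Riemann--Lebesgue lemma give
\begin{equation}\label{Weyl}
\lim_{\eps\to0}\int_I\Psi(t,g(t/\eps))\dd t=\int_I\int_\G\Psi(t,g)\dd g\dd t,\qquad\Psi\in L^1(I;C(\G)).
\end{equation}

\begin{defi}\label{Weak}
Let $V$ be a weakly continuous map from an interval $I$ to $L^2(\T;\R^{1+d})$, whose first component has zero mean, and let $w(t,g,x)$ be the velocity component of $S(g)V(t)$. We say that $V$ is a weak solution of the averaged Toner--Tu system if, locally in time, $V\in L^2_tH^1_x$ and $w\in L^4_{t,g,x}$, and if
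\begin{equation}\label{AveTT}
\ddt(V,\Phi)=\int_\G\int_{\T}\{a\,w\cdot\phi+\Sigma(w):\nabla\phi-\Sigma(w)w\cdot\phi\}\dd x\dd g
\end{equation}
in the sense of distributions, for any trigonometric polynomial $\Phi$. Here $\phi$ is the velocity component of $S(g)\Phi$.
\end{defi}

Global hydrodynamic limits for large data, such as those of \cite{BGL,GSR} for the Boltzmann equation, rely on an $H$-theorem. The free energy dissipated by $Q$ contains the term $-\rho|u|^2/(2\sigma)$, whose integral is not conserved by the transport. Our starting point is that, at the critical noise, the Boltzmann entropy itself decreases. For probability densities $p,M$ on $\sph$, with $u=\ave{\omega p}$, we set
\[
h(p|M)=\ave{p\log\frac pM},\qquad h(p)=h(p|1),\qquad
D(p)=\frac1d\ave{\frac{|\nabla_\omega p|^2}p}-(d-1)|u|^2 .
\]

\begin{pro}\label{Coercive}
There is $C=C(d)$ such that any smooth positive probability density $p$ on $\sph$ satisfies
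\[
|u|^4+\|p-1-d\,\omega\cdot u\|_{L^1}^2\le CD(p),\qquad \frac d2|u|^2\le h(p)\le C(D(p)+|u|^2).
\]
\end{pro}

We write $H(f|M)=\int\ave{f\log(f/M)}\dd x$ and $H(f)=H(f|1)$. Our main result is the following.

\begin{theorem}\label{Main}
Let $d\ge2$, $a\in\R$, and let $f^\eps$ be solutions of \eqref{Scaled}, with $\eps\searrow0$. Assume that $H(f^\eps(0))$ is bounded or, more generally, that $\eps^{2/3}\log(2+H(f^\eps(0)))\to0$.
\begin{enumerate}
\item There are a subsequence and a weak solution $V$ of the averaged Toner--Tu system on $]0,+\infty[$ such that, with $(n_\eps,w_\eps)(t)=S(t/\eps)V(t)$,
\begin{equation}\label{Conv}
\frac{f^\eps-1}\eps-(n_\eps+d\,\omega\cdot w_\eps)\to0\quad\mbox{in }L^1(]t_0,T[\times\T\times\sph),\qquad0<t_0<T<+\infty .
\end{equation}
\item Assume that $H(f^\eps(0))=O(\eps^2)$ and that $\eps^{-1}(\rho^\eps-1,j^\eps)(0)\to V^{\rm in}$ in the sense of distributions. Then we can take $t_0=0$, and $V$ is a weak solution on $[0,+\infty[$ with $V(0)=V^{\rm in}$. If $d=2$, this solution is unique and the whole family converges. The same holds on $[0,T]$ in any dimension if some weak solution issued from $V^{\rm in}$ belongs to $L^2(0,T;H^s)$, $s>d/2$.
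\item If moreover $V^{\rm in}=(0,v^{\rm in})$ with $\Div\,v^{\rm in}=0$, then $n_\eps=0$ and $w_\eps=v$ for all times, where $v$ is a weak solution of the incompressible Toner--Tu equation
\begin{equation}\label{ITT}
\partial_tv+\frac{2d-1}{2(d+2)}(v\cdot\nabla)v+\nabla\varpi=\frac{\Delta v}{2(d+2)}+\Big(a-\frac{d-1}{d+2}|v|^2\Big)v,\quad\Div\,v=0,\quad v(0)=v^{\rm in}.
\end{equation}
\end{enumerate}
\end{theorem}

The bound $H=O(\eps^2)$, which is an assumption in \cite{BGL,GSR}, is not required in the first statement. The equation produces it after an initial layer.

\begin{theorem}\label{Universal}
There are $a_1,C>0$, depending only on $d$, such that if $|a|\le a_1\eps^{-2/3}$, any solution of \eqref{Scaled} satisfies
\[
H(f(t))\le C\eps^2\Big(a_++\frac1t\Big)\qquad\mbox{for all }\ t\ge C\eps^{2/3}\log\Big(2+\frac{H(\fin)}{\eps^2}\Big).
\]
\end{theorem}

Our last result describes the phase transition in a fixed box.

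\begin{theorem}\label{Transition}
There are $a_0,C>0$, depending only on $d$, such that the following holds for any $\eps\in\,]0,1]$ and any solution of \eqref{Scaled}.
\begin{enumerate}
\item If $\sigma>1/d$, then $H(f(t))\to0$ exponentially fast. If $\sigma=1/d$, then $H(f(t))=O(1/t)$.
\item If $\sigma<1/d$, then
$\displaystyle\limsup_{T\to+\infty}\frac1T\int_0^T\!\!\int_{\T}\rho|u|^4\dd x\dd t\le C\Big(\frac1d-\sigma\Big)^2$.
\item If $0<a\le a_0$, there is $y\in\R^d$, with $|y|=y_*$ or $y=0$, such that $H(f(t)|M_y)\to0$ exponentially fast.
\end{enumerate}
\end{theorem}

The first two statements say that the transition is continuous, uniformly with respect to the size of the box. No band or other ordered pattern persists at or above the critical noise. Below it, the time averaged order parameter of any solution is $O(\sqrt{1/d-\sigma})$. In the third statement the case $y=0$ cannot be removed, since the symmetry $f(-x,-\omega)=f(x,\omega)$ is propagated. A restriction on $a$ is also natural there, because \eqref{ITT} has non constant stationary shear flows for $a>2\pi^2/(d+2)$. All our results use the normalization $u=j/\rho$, and we make no claim on models whose threshold depends on the density.

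Besides Proposition \ref{Coercive}, we use two tools. The first one is the optimal transport corrector introduced by Lu \cite{Lu} for the linear Langevin equation. We adapt it to velocities on a sphere and to a dissipation which is only quartic in $u$. The second one is a space-time inequality of Korn type for the moment system, which replaces velocity averaging. The use of Korn inequalities in kinetic theory goes back to Desvillettes and Villani \cite{DV}.

The paper is divided as follows. Section \ref{SecEnt} deals with the entropy dissipation. In Section \ref{SecRel} we prove Theorem \ref{Universal} and the first two statements of Theorem \ref{Transition}. The Toner--Tu equations are derived in Section \ref{SecLim}, and the convergence to equilibrium below the threshold is proved in Section \ref{SecLong}. Three technical proofs are postponed to the appendices. Unless otherwise stated, $c,C$ are positive constants depending only on $d$, and $\int$ is the integral over $\T$.

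\section{The entropy dissipation at the critical noise}\label{SecEnt}

We need a slightly more precise form of a property of $\lambda$ from \cite{FL,BC17}.

\begin{lemma}\label{Kappa}
The function $\kappa(l)=\lambda(l)/l$ satisfies $\kappa(0)=1/d$, $\kappa(+\infty)=0$ and $\kappa'<0$ on $]0,+\infty[$. Moreover $\Lambda(l)\le l^2/(2d)-cl^4$ for $0\le l\le d$.
\end{lemma}

\begin{proof}
The Bessel equation for $e^\Lambda$ reads $\lambda'=1-(d-1)\lambda/l-\lambda^2$, cf.\ \cite[Section 2]{BC17}. Thus $\kappa$, which is smooth, even and positive, solves $l\kappa'=1-d\kappa-l^2\kappa^2$. It follows that $\kappa=\frac1d-\frac{l^2}{d^2(d+2)}+O(l^4)$, so $\kappa'<0$ for small $l>0$. At a first positive zero of $\kappa'$, the differentiated equation would give $\kappa''=-2\kappa^2<0$, which is impossible. Hence $\kappa\le1/d-cl^2$ on $[0,d]$, and we integrate $\Lambda'=l\kappa$. Finally $\kappa\le1/l$.
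\end{proof}

We recall Pinsker's inequality $\|p-M\|_{L^1}^2\le2h(p|M)$, the entropy inequality
\begin{equation}\label{Gibbs}
\ave{p\varphi}\le h(p)+\log\ave{e^\varphi},
\end{equation}
and the sharp logarithmic Sobolev inequality on $\sph$ (\cite{W} for $d=2$, \cite{MW} for $d\ge3$)
\begin{equation}\label{LSI}
2(d-1)\,h(p)\le\ave{|\nabla_\omega p|^2/p}.
\end{equation}

\begin{proof} (of Proposition \ref{Coercive})\\
Taking $\varphi=d\,\omega\cdot u$ in \eqref{Gibbs}, Lemma \ref{Kappa} gives $h(p)\ge\frac d2|u|^2+c|u|^4$. Together with \eqref{LSI}, this proves the bounds on $h(p)$ and the inequality $D\ge c|u|^4$.

We decompose $\sqrt p=\alpha+\omega\cdot b+\zeta$, where $\alpha>0$ is constant and $\zeta$ contains the spherical harmonics of degree at least two. Norms being taken in $L^2(\sph)$, we set
\[
s^2=|b|^2/d+\|\zeta\|^2=1-\alpha^2\le1 .
\]
By parity and orthogonality, $u=2\alpha b/d+\ave{\omega\,\zeta\,(2\omega\cdot b+\zeta)}$. Therefore $|u|\le2|b|/d+2s\|\zeta\|$, and $|u|^2\le4|b|^2/d^2+Cs^2\|\zeta\|$. The first two positive eigenvalues of $-\Delta_\omega$ are $d-1$ and $2d$, so
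\[
\ave{|\nabla_\omega p|^2/p}=4\|\nabla_\omega\sqrt p\|^2\ge4(d-1)|b|^2/d+8d\|\zeta\|^2 .
\]
The terms in $|b|^2$ cancel in $D$. We obtain $D\ge8\|\zeta\|^2-Cs^2\|\zeta\|$, and thus $\|\zeta\|^2\le C(D+s^4)$.

The last displayed inequality also gives $s^2\le C(D+|u|^2)$. Multiplying by $s^2\le1$ and using Young's inequality, we get $s^4\le C(D+|u|^4)\le CD$. Expanding the square of $\sqrt p$ now yields
\[
\|p-1-2\omega\cdot b\|_{L^1}\le2\|\zeta\|+Cs^2\le C\sqrt D .
\]
Taking the first moment, we find $|du-2b|\le C\sqrt D$, which ends the proof.
\end{proof}

Let $f$ be a solution of \eqref{Scaled}. From now on $p=f/\rho$, and
\[
H_\rho=\int\rho\log\rho,\qquad H=H(f)=H_\rho+\int\rho\,h(p),\qquad\cD=\int\rho\,D(p).
\]
As $\Div_\omega(Pu)=-(d-1)\omega\cdot u$, we have
\begin{equation}\label{LocDiss}
-\ave{Q(p)\log p}=\sigma\ave{|\nabla_\omega p|^2/p}-(d-1)|u|^2=d\sigma D(p)-da\eps^2|u|^2 .
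\end{equation}
Since $Q(f)=\rho Q(p)$, this gives the entropy balance
\begin{equation}\label{HThm}
\ddt H+\frac{d\sigma}{\eps^2}\cD=da\int\rho|u|^2\le2a_+H .
\end{equation}

We also need three moment equations. Consider the harmonic tensors
\[
Y_2=(\omega\otimes\omega)^\circ,\qquad
(Y_3)_{ikl}=\omega_i\omega_k\omega_l-\frac{\delta_{ik}\omega_l+\delta_{il}\omega_k+\delta_{kl}\omega_i}{d+2},
\]
and the moments $q_i=\ave{Y_i\,p}$, $i\in\{2,3\}$. The tensors $Y_i$ are orthogonal to affine functions, so Proposition \ref{Coercive} implies
\begin{equation}\label{Moments}
|u|^2+|q_2|+|q_3|\le C\sqrt{D(p)} .
\end{equation}
Integrating \eqref{Scaled} against $1$, $\omega$ and $Y_2$, we obtain
\begin{align}
\eps\partial_t\rho+\Div\,j&=0,\label{M0}\\
\eps\partial_tj+\frac1d\nabla\rho+\Div(\rho q_2)&=\frac1\eps\rho F,\label{M1}\\
\eps\partial_t(\rho q_2)+\frac2{d+2}(\nabla j)^\circ+\Div(\rho q_3)&=\frac1\eps\rho F_2,\label{M2}
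\end{align}
where, after integration by parts on the sphere,
\begin{equation}\label{Forces}
F:=\ave{\omega Q(p)}=a\eps^2u-q_2u,\qquad
F_2:=\ave{Y_2Q(p)}=-2d\sigma q_2+\frac{2d}{d+2}(u\otimes u)^\circ-2q_3u .
\end{equation}

\section{The relaxation of the entropy}\label{SecRel}

The dissipation $\cD$ does not control $H_\rho$, and we recover it through optimal transport. By \cite{CE}, for any smooth positive probability density $\rho$ on $\T$ there is a unique smooth periodic $\psi$, with zero mean, such that
\[
B:=I_d+\nabla^2\psi>0,\qquad\det B=\rho .
\]
The diffeomorphism $x+\nabla\psi$ is the optimal map from $\rho\dd x$ to $\mathrm dx$, and $|\nabla\psi|$ is the distance on $\T$ between $x$ and its image. By the implicit function theorem, $\psi$ is smooth in $t$ along a solution. Talagrand's inequality on the torus \cite{OV} gives
\begin{equation}\label{Talagrand}
|\nabla\psi|\le C,\qquad\int\rho|\nabla\psi|^2\le CH_\rho .
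\end{equation}
The inverse map has the form $x'+\nabla\psi^*(x')$ with $\psi^*$ periodic. Changing variables, we deduce that
\begin{equation}\label{Null}
\int\rho\nabla\psi=0,\qquad\int\rho\,(I_d-B^{-1})=0 .
\end{equation}
Following \cite{Lu}, we introduce the corrector $\cC=-\int j\cdot\nabla\psi$.

\begin{pro}\label{Corrector}
There is $\delta_0=\delta_0(d)>0$ such that, at any time and for any probability density $M$ on $\sph$ with $\|M-1\|_{L^\infty}\le\delta_0$,
\[
|\cC|\le CH(f|M),\qquad
\eps\ddt\cC\le-\frac{H_\rho}{2d}+C\int\rho\,h(p|M)-\frac1\eps\int\rho F\cdot\nabla\psi .
\]
\end{pro}

\begin{proof}
Let $\Theta=\ave{\omega\otimes\omega\,p}-u\otimes u$ be the covariance of $p$, and let $\bar u,\bar\Theta$ be the mean and the covariance of $M$. We choose $\delta_0\le1/2$ so that $|\bar\Theta-I_d/d|\le1/(4d)$. Pinsker's inequality gives
\begin{equation}\label{Pinsker}
|u-\bar u|^2+|\Theta-\bar\Theta|^2\le Ch(p|M).
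\end{equation}
Put $z=\rho(u-\bar u)$. By \eqref{Null}, $\cC=-\int z\cdot\nabla\psi$. The first bound follows from \eqref{Talagrand}, \eqref{Pinsker} and $H(f|M)=H_\rho+\int\rho\,h(p|M)$.

{\it Step 1: the time derivative.} Let $\varphi=\eps\partial_t\psi+\bar u\cdot\nabla\psi$. We apply $\eps\partial_t+\bar u\cdot\nabla$ to $\det B=\rho$. The cofactor matrix $\rho B^{-1}$ is divergence free, so $\Div(\rho B^{-1}\nabla\varphi)=-\Div\,z$. Multiplying by $\varphi$ and using the Cauchy--Schwarz inequality, we get
\[
-\int z\cdot\nabla\varphi=\int\rho\,\nabla\varphi\cdot B^{-1}\nabla\varphi\le\int\rho\,(u-\bar u)\cdot B(u-\bar u).
\]
Differentiating $\int\rho\nabla\psi=0$ gives $\eps\int\rho\nabla\partial_t\psi=-\int\nabla^2\psi\,j$. Therefore
\[
-\eps\int j\cdot\nabla\partial_t\psi=-\int z\cdot\nabla\varphi+\int(z+j)\cdot\nabla^2\psi\,\bar u
\le\int\rho|u-\bar u|^2+\int\rho\,u\otimes u:\nabla^2\psi .
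\]
The momentum flux in \eqref{M1} is $\rho(\Theta+u\otimes u)$. The terms in $u\otimes u$ cancel, and we find
\begin{equation}\label{Accel}
\eps\ddt\cC\le\int\rho\,\Theta:(I_d-B)+\int\rho|u-\bar u|^2-\frac1\eps\int\rho F\cdot\nabla\psi .
\end{equation}

{\it Step 2: the stress term.} Let $N=\bar\Theta-I_d/(2d)\ge I_d/(4d)$ and
\[
X=\Theta:(I_d-B)+N:(I_d-B^{-1})+\frac1{2d}\log\det B .
\]
By \eqref{Null}, $\int\rho\,\Theta:(I_d-B)=\int\rho X-H_\rho/(2d)$. It remains to prove that $X\le Ch(p|M)$ pointwise. Put $E=\Theta-\bar\Theta$. In an eigenbasis of $B$, with eigenvalues $b_i>0$,
\[
X=\sum_i\Big\{E_{ii}(1-b_i)-N_{ii}\frac{(b_i-1)^2}{b_i}-\frac{b_i-1-\log b_i}{2d}\Big\}.
\]
If $|E|\le1/(8d)$, the terms with $b_i\ge2$ are non positive and the others are at most $2d|E|^2$. We conclude by \eqref{Pinsker}.

If $|E|>1/(8d)$, then $h(p|M)\ge c$. Let $\nu\in\,]0,1]$ be the smallest eigenvalue of $\Theta$, with unit eigenvector $e$. The definition of $X$ gives
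\[
X\le C+\sum_i\Big(-\nu b_i+\frac{\log b_i}{2d}\Big)\le C+\frac12\log\frac1\nu .
\]
The set $A=\{|(\omega-u)\cdot e|^2\le2\nu\}$ satisfies $\ave{p\,{\bf 1}_A}\ge1/2$, by Chebyshev's inequality. It lies in a slab of width $2\sqrt{2\nu}$, so $\ave{{\bf 1}_A}\le C\nu^{1/4}$. Applying \eqref{Gibbs} to $\frac14\log(1/\nu){\bf 1}_A$, we obtain
\[
\frac18\log\frac1\nu\le h(p)+C\le h(p|M)+C\le Ch(p|M).\qedhere
\]
\end{proof}

\begin{proof} (of Theorem \ref{Universal})\\
For the moment we only assume that $\sigma\ge1/(2d)$. By \eqref{Moments} and \eqref{Forces}, $|F|\le|a|\eps^2|u|+CD^{3/4}$. By \eqref{Talagrand}, $\int\rho|\nabla\psi|^4\le CH_\rho$. H\"older's inequality yields
\[
\frac1\eps\int\rho|F||\nabla\psi|\le C|a|\eps\Big(\int\rho|u|^2\Big)^{1/2}H_\rho^{1/2}+\frac C\eps\,\cD^{3/4}H_\rho^{1/4}.
\]
We apply Proposition \ref{Corrector} with $M=1$. Young's inequality and the bound on $h(p)$ in Proposition \ref{Coercive} give
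\[
\eps\ddt\cC\le-\frac H{4d}+C\eps^{-4/3}\cD+C(1+a^2\eps^2)\int\rho|u|^2 .
\]
Consider $H_\theta=H+\theta\eps\,\cC$, where $0<\theta\le\theta_*:=c_*/(\eps^{2/3}+|a|\eps^2)$. If $c_*=c_*(d)$ is small, then $H/2\le H_\theta\le2H$ and, by \eqref{HThm},
\begin{equation}\label{Lyap}
\ddt H_\theta\le-\frac{\theta H}{4d}-\frac{\cD}{4\eps^2}+(da+|a|+C\theta)\int\rho|u|^2 .
\end{equation}
As $\int\rho|u|^2\le C\cD^{1/2}$, the sum of the last two terms is at most $C\eps^2(a_++\theta)^2$. Hence, if $a_+\le\theta\le\theta_*$,
\begin{equation}\label{OneScale}
H(t)\le4e^{-\theta(t-s)/(8d)}H(s)+C_1\eps^2\theta,\qquad0\le s\le t .
\end{equation}

Take $a_1=\min\{c_*/2,1/4\}$ and $\theta_k=2^{-k}a_1\eps^{-2/3}$. The hypothesis $|a|\le\theta_0$ implies $\sigma\ge1/(2d)$ and $\theta_0\le\theta_*$. By induction, \eqref{OneScale} shows that, as long as $\theta_k\ge a_+$,
\[
H(t)\le2C_1\eps^2\theta_k\ \mbox{ for }t\ge t_k,\qquad
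t_0=C\eps^{2/3}\log\Big(2+\frac{H(0)}{\eps^2}\Big),\quad t_k=t_{k-1}+\frac{8d\log16}{\theta_k}.
\]
We have $t_k\le t_0+C_2/\theta_k$, and we may assume that $t_0\ge C_2/\theta_0$. Given $t\ge2t_0$, pick the largest $k$ such that $\theta_k\ge\max\{a_+,2C_2/t\}$. Then $t\ge t_k$ and $\theta_k<2\max\{a_+,2C_2/t\}$, which proves the theorem.
\end{proof}

\begin{proof} (of Theorem \ref{Transition}, statements 1 and 2)\\
If $a<0$, the last term in \eqref{Lyap} is non positive for small $\theta$, so $H$ decays exponentially. The case $a=0$ is contained in Theorem \ref{Universal}.

The second statement is trivial if $\sigma<1/(2d)$, since $|u|\le1$. Otherwise, let $m_T$ be the time average in the statement. Integrating \eqref{HThm} and using $D\ge c|u|^4$, we get $c\,m_T\le\eps^2H(0)/T+da\eps^2m_T^{1/2}$. We let $T\to+\infty$.
\end{proof}

\section{The limit model}\label{SecLim}

The compactness comes from the left hand sides of \eqref{M0}--\eqref{M2}, which contain the overdetermined elliptic operator
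\[
\cA_\eps(n,m)=\Big(\eps\partial_tn+\Div\,m,\ \ \eps\partial_tm+\frac1d\nabla n,\ \ (\nabla m)^\circ\Big).
\]
The next lemma is proved in Appendix \ref{AppKorn}.

\begin{lemma}\label{Korn}
There are linear operators $K_0,K_1,K_2$, acting on functions on $\R\times\T$, with the following properties. They are bounded on $L^2$ and from $L^1$ to weak $L^1$, and $K_0$ is bounded from $L^2$ to $L^2_tH^1_x$, with norms depending only on $d$. If $Z$, $R_i$ and $r=r(t)$ are smooth, compactly supported in time, and
\begin{equation}\label{KornEq}
\cA_\eps Z=R_0+\eps\partial_tR_1+\Div\,R_2+r(t),
\end{equation}
then $Z-\int Z\dd x=K_0R_0+K_1R_1+K_2R_2$.
\end{lemma}

We also need two properties of the limit system, proved in Appendix \ref{AppAve}.

\begin{pro}\label{LimitProp}
Let $V$ be a weak solution of the averaged Toner--Tu system on $[0,T]$.
\begin{enumerate}
\item If $d=2$, or if $V\in L^2(0,T;H^s)$ with $s>d/2$, there is no other weak solution with the same initial value.
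\item If $V(0)=(0,v^{\rm in})$ with $\Div\,v^{\rm in}=0$, then $V=(0,v)$, where $v$ is a weak solution of \eqref{ITT}.
\end{enumerate}
\end{pro}

\begin{proof} (of Theorem \ref{Main})\\
Fix $I=\,]t_0,T[$. For small $\eps$ we have $H(f^\eps(t_0))\le C\eps^2$. This follows from Theorem \ref{Universal} if $t_0>0$, and it is the hypothesis of statement 2 if $t_0=0$. In this proof the constants may depend on $I$, $a$ and this bound, but not on $\eps$. We drop the index $\eps$ on $\rho,u,j,q_i$ and set
\[
U^\eps=(n^\eps,m^\eps)=\frac{(\rho-1,j)}\eps,\qquad
\gamma^\eps=\frac{\sqrt\rho-1}\eps,\qquad v^\eps=\frac{\rho^{1/4}u}\eps,\qquad\Sigma^\eps=\frac{\sqrt\rho\,q_2}{\eps^2}.
\]

{\it Step 1: uniform bounds.} By \eqref{HThm}, $\sup_IH\le C\eps^2$ and $\int_I\cD\dd t\le C\eps^4$. We use Proposition \ref{Coercive}, \eqref{Moments} and $(\sqrt\rho-1)^2\le\rho\log\rho-\rho+1$. They show that $\gamma^\eps$ and $\sqrt\rho\,u/\eps$ are bounded in $L^\infty_tL^2_x$, that $v^\eps$ is bounded in $L^4_{t,x}$, and that $\Sigma^\eps$ and $\sqrt\rho\,q_3/\eps^2$ are bounded in $L^2_{t,x}$. In particular
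\begin{equation}\label{Split}
U^\eps=(2\gamma^\eps,\sqrt\rho\,u/\eps)+O(\eps)\quad\mbox{in }L^\infty_tL^1_x ,
\end{equation}
and $\rho\to1$ in $L^\infty_tL^1_x$. Proposition \ref{Coercive} also gives
\begin{equation}\label{Micro}
(f^\eps-1)/\eps=n^\eps+d\,\omega\cdot m^\eps+O(\eps)\quad\mbox{in }L^1_{t,x,\omega}.
\end{equation}
The moment equations become $\eps\partial_tn^\eps+\Div\,m^\eps=0$ and
\begin{align}
\eps\partial_tm^\eps+\frac1d\nabla n^\eps&=\eps\big\{am^\eps-\Div(\sqrt\rho\,\Sigma^\eps)-\rho^{1/4}\Sigma^\eps v^\eps\big\},\label{N1}\\
(\nabla m^\eps)^\circ&=-(d+2)\Sigma^\eps+d\,(v^\eps\otimes v^\eps)^\circ+r_0^\eps+\eps\partial_tr_1^\eps+\Div\,r_2^\eps,\label{N2}
\end{align}
where $r_i^\eps=O(\eps)$ in $L^1_{t,x}$. Indeed, $r_1^\eps$ and $r_2^\eps$ are multiples of $\rho q_2/\eps$ and $\rho q_3/\eps$. The term $r_0^\eps$ collects a multiple of $\rho q_3u/\eps^2$ and the errors made by replacing $\sqrt\rho=1+\eps\gamma^\eps$ and $d\sigma$ by $1$.

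{\it Step 2: filtering the sound waves.} Let $V^\eps(t)=S(-t/\eps)U^\eps(t)$. The braces in \eqref{N1} are bounded in $L^{4/3}(I;H^{-s})$ for $s>1+d/2$, hence so is $\partial_tV^\eps$. By Ascoli's theorem, a subsequence of $V^\eps$ converges in $C(\bar I;H^{-s-1})$ to some $V$. By \eqref{Split}, $V$ is bounded and weakly continuous in $L^2$. We set $W^\eps=(n_\eps,w_\eps)=S(t/\eps)V(t)$. Then $U^\eps-W^\eps\to0$ in $C(\bar I;H^{-s-1})$.

{\it Step 3: strong convergence.} Take $\chi\in C_c^\infty(I)$, $0\le\chi\le1$. By \eqref{N1} and \eqref{N2}, $Z=\chi U^\eps$ satisfies \eqref{KornEq} with $r=0$ and $R_1,R_2=O(\eps)$ in $L^1$. The source $R_0$ is the sum of a term $O(\eps)$ in $L^1$ and of a term bounded in $L^2$ independently of $\chi$. By Lemma \ref{Korn}, there are functions $X^\eps$, bounded in $L^2_tH^1_x$ independently of $\chi$, such that $\chi U^\eps-X^\eps\to0$ in measure. This difference is equi-integrable on $I\times\T$ by \eqref{Split}, so it tends to $0$ in $L^1$.

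Let $\Pi_N$ be the projection on the frequencies $|k|\le N$. By Step 2, $\Pi_N(X^\eps-\chi W^\eps)\to0$ in $L^1(I;H^1)$. Since $S$ is unitary, we also have
\[
\|(1-\Pi_N)(X^\eps-\chi W^\eps)\|_{L^2(I\times\T)}\le C/N+C\|(1-\Pi_N)V\|_{L^2(I\times\T)} .
\]
Letting $\eps\to0$ and then $N\to+\infty$ shows that $\chi(U^\eps-W^\eps)\to0$ in $L^1$. As $U^\eps$ and $W^\eps$ are bounded in $L^\infty_tL^1_x$, we conclude that
\begin{equation}\label{Strong}
U^\eps-W^\eps\to0\quad\mbox{in }L^1(I\times\T).
\end{equation}
With \eqref{Micro}, this proves \eqref{Conv}. Moreover $\|\Pi_NV(t)\|_{H^1}=\|\Pi_NW^\eps(t)\|_{H^1}$, so Fatou's lemma bounds $\chi\Pi_NV$ in $L^2_tH^1_x$ independently of $\chi$ and $N$. Thus $V\in L^2(I;H^1)$.

{\it Step 4: the nonlinear terms.} Let $w$ be associated to $V$ as in Definition \ref{Weak}, so that $w_\eps(t)=w(t,g(t/\eps))$. We have $v^\eps-m^\eps=(1-\rho^{3/4})v^\eps\to0$ in $L^1$. Hence $v^\eps-w_\eps\to0$ in $L^1$, by \eqref{Strong}. Let $\beta_R$ be the projection of $\R^d$ on the ball of radius $R$. Then $\beta_R(v^\eps)-\beta_R(w_\eps)\to0$ in $L^4$, and the $L^4$ bound on $v^\eps$ gives
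\begin{equation}\label{Trunc}
\limsup_{\eps\to0}\|\beta_R(w_\eps)\|_{L^4}\le C,\qquad
\limsup_{\eps\to0}\|v^\eps-\beta_R(w_\eps)\|_{L^2}\le C/R .
\end{equation}
By \eqref{Weyl} and monotone convergence, $w\in L^4(I\times\G\times\T)$.

We call test function a finite sum $\phi$ of products of a function in $C_c^\infty(I)$, a character of $\G$ and a trigonometric polynomial in $x$. We write $A^\eps\rightharpoonup A$ if, for any test function,
\[
\int_I\!\int A^\eps(t,x)\,\phi(t,g(t/\eps),x)\dd x\dd t\to\int_I\!\int_\G\!\int A\,\phi\dd x\dd g\dd t .
\]
By \eqref{Weyl}, \eqref{Strong} and \eqref{Trunc}, $m^\eps\rightharpoonup w$ and $v^\eps\otimes v^\eps\rightharpoonup w\otimes w$. The derivatives $\eps\partial_t$ and $\nabla$ of $\phi(t,g(t/\eps),x)$ are bounded, so \eqref{N2} yields
\[
\Sigma^\eps\rightharpoonup\Sigma(w),\qquad\sqrt\rho\,\Sigma^\eps\rightharpoonup\Sigma(w).
\]
Since $\Sigma^\eps$ is bounded in $L^2$, the first convergence extends by density to all $\phi\in L^2(I;C(\G;L^2))$. This space contains the product of $\beta_R(w)$ with any test function, so $\Sigma^\eps\beta_R(w_\eps)\rightharpoonup\Sigma(w)\beta_R(w)$. We use \eqref{Trunc} and $\|\rho^{1/4}-1\|_{L^4}\to0$, and let $R\to+\infty$. This gives
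\[
\rho^{1/4}\Sigma^\eps v^\eps\rightharpoonup\Sigma(w)w .
\]
Finally, with the notation of Definition \ref{Weak} and $\phi^\eps=\phi(g(t/\eps),x)$, the equation \eqref{N1} gives
\[
\ddt(V^\eps,\Phi)=\int\{am^\eps\cdot\phi^\eps+\sqrt\rho\,\Sigma^\eps:\nabla\phi^\eps-\rho^{1/4}\Sigma^\eps v^\eps\cdot\phi^\eps\},
\]
and we obtain \eqref{AveTT} in the limit.

A diagonal extraction over the intervals $I$ proves the first statement. When $t_0=0$, Step 2 gives $V(0)=V^{\rm in}$. The remaining statements follow from Proposition \ref{LimitProp}.
\end{proof}

\section{The long time behavior below the threshold}\label{SecLong}

In this section $0<a\le a_0$, with $a_0=a_0(d)$ small, and $\mu=a\eps^2$. Let $\xi(t)=\int j$ be the global mean velocity. By Theorem \ref{Universal} and Proposition \ref{Coercive}, there is $t_1$ such that
\begin{equation}\label{SmallXi}
H(t)+|\xi(t)|^2\le C\mu,\qquad t\ge t_1 .
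\end{equation}
We work on $[t_1,+\infty[$ with the free energy $\cE=H-|\xi|^2/(2\sigma)$. Unlike the local free energy, it is conserved by the transport. We introduce
\[
G=\frac1\sigma\ave{\frac{|\sigma\nabla_\omega p-pPu|^2}p},\qquad\Gamma=G+(|u|^2+|\xi|^2)|u-\xi|^2,
\]
\[
\cG=\frac1{\eps^2}\int\rho\,\Gamma,\qquad\cU=\int\rho|u-\xi|^2,\qquad\cN=\cG+\cU+H_\rho .
\]
All these quantities vanish on the homogeneous equilibria.

For $|y|\le1$ the density $M_y$ is bounded above and below. By \eqref{LSI} and the Holley--Stroock perturbation lemma \cite{HS}, $h(p|M_y)\le C\ave{p|\nabla_\omega\log(p/M_y)|^2}$. Taking $y=u$ and $y=\xi$, we get
\begin{equation}\label{LocLSI}
\|p-M_u\|_{L^1}^2\le CG,\qquad h(p|M_\xi)\le C(G+|u-\xi|^2),\qquad H(f|M_\xi)\le C\cN .
\end{equation}
Let $\bar q_i(y)=\ave{Y_iM_y}$, which is smooth and $O(|y|^2)$, and let $\bar F=\mu\xi-\bar q_2(\xi)\xi$. From \eqref{LocLSI}, \eqref{Forces} and \eqref{SmallXi} we deduce
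\begin{equation}\label{Deviations}
\begin{gathered}
|q_i-\bar q_i(\xi)|\le C\sqrt\Gamma,\qquad|F-\bar F|\le\mu|u-\xi|+C\sqrt\Gamma,\\
|\bar q_i(\xi)|+|\bar F|\le C\mu,\qquad|F|+|F_2|\le C\sqrt G .
\end{gathered}
\end{equation}
The last bound comes from the divergence form of $Q$ and the Cauchy--Schwarz inequality.

\begin{lemma}\label{FreeEnergy}
If $a_0$ is small enough, then $\ddt\cE\le-c\,\cG+Ca\,\cU$ for $t\ge t_1$.
\end{lemma}

\begin{proof}
As $F=-\ave{\sigma\nabla_\omega p-pPu}$, we have $-\ave{Q(p)\log p}=G-F\cdot u/\sigma$. Moreover $\eps^2\xi'=\int\rho F$ and $\int\rho\bar F\cdot(u-\xi)=0$. Therefore
\[
\eps^2\ddt\cE=-\int\rho X+\frac\mu\sigma\,\cU,\qquad
X:=G+\frac1\sigma\big(q_2u-\bar q_2(\xi)\xi\big)\cdot(u-\xi).
\]
We prove that $X\ge c\,\Gamma$ pointwise. Let $\delta>0$ be small.

Assume first that $D(p)\le\delta$, and write $o(1)$ for quantities which tend to $0$ with $\delta+a_0$. By Proposition \ref{Coercive}, $|u|+\|p-1\|_{L^1}=o(1)$. Put $E=q_2-\bar q_2(u)$. Since $\sigma\nabla_\omega M_u=M_uPu$, we have
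\[
F_2=-2d\sigma E+\ave{(p-M_u)\,Pu\cdot\nabla_\omega Y_2}=-2d\sigma E+o(1)\sqrt G .
\]
For a traceless symmetric matrix $N$, we have $\ave{|\nabla_\omega(N:Y_2)|^2}=4|N|^2/(d+2)$. Hence
\[
|N:F_2|^2\le\sigma G\ave{p|\nabla_\omega(N:Y_2)|^2}=\Big(\frac4{d(d+2)}+o(1)\Big)G|N|^2 ,
\]
and thus $|E|^2\le(1+o(1))\,G/(d(d+2))$. On the other hand, $\bar q_2$ is analytic and even, with
\[
\bar q_2(y)y=\frac{d-1}{\sigma^2d^2(d+2)}|y|^2y+O(|y|^5).
\]
Let $z^2=(|u|^2+|\xi|^2)|u-\xi|^2$, $z\ge0$. Since $(|u|^2u-|\xi|^2\xi)\cdot(u-\xi)\ge z^2/2$, we obtain
\[
X\ge G-\Big(\sqrt{\frac d{d+2}}+o(1)\Big)\sqrt G\,z+\Big(\frac{d(d-1)}{2(d+2)}-o(1)\Big)z^2 .
\]
The limiting quadratic form in $(\sqrt G,z)$ is positive definite, because $1<2(d-1)$. Thus $X\ge c\,\Gamma$ for small $\delta$ and $a_0$. We fix such a $\delta$.

If $D(p)>\delta$, the identity \eqref{LocDiss} gives $X=d\sigma D+O(|\xi|+\mu)$ and $\Gamma\le C(D+1)$. After decreasing $a_0$, we get again $X\ge D/4\ge c\,\Gamma$.
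\end{proof}

\begin{lemma}\label{Window}
If $a_0$ is small enough, then for any $\ell\in\R$ and any $T,T'$ with $t_1\le T<T'-1$,
\[
\int_{T+1}^{T'}\cN\dd t\le C\cB,\qquad\cB:=\int_{[T,T+1]\cup[T',T'+1]}(\cN+|\cE-\ell|)\dd t .
\]
\end{lemma}

\begin{proof}
We write $[\,\cdot\,]$ for the time integral over $J=[T+1,T']$. Let $\chi$ be smooth, supported in $[T,T'+1]$, equal to $1$ on $J$, with $0\le\chi\le1$ and $|\chi'|\le2$.

We apply Proposition \ref{Corrector} with $M=M_\xi$. By \eqref{Null} we may replace $F$ by $F-\bar F$ there. Using \eqref{Talagrand}, \eqref{LocLSI} and \eqref{Deviations}, we obtain
\[
|\cC|\le C\cN,\qquad\eps\ddt\cC\le-\frac{H_\rho}{4d}+C(\cU+\cG).
\]
Integrating this inequality and that of Lemma \ref{FreeEnergy} against $\chi$ gives
\begin{equation}\label{TwoBounds}
[\cG]\le C(a[\cU]+\cB),\qquad[\cN]\le C([\cU]+\cB).
\end{equation}

It remains to estimate $[\cU]$. The function $Z=(\rho-1,j-\xi)$ has zero mean in $x$. In \eqref{M1} and \eqref{M2} we subtract from $\rho q_i$ and $\rho F$ the quantities $\bar q_i(\xi)$ and $\bar F$, which depend only on $t$. Put $e_0=\sqrt\rho\,|u-\xi|+|\sqrt\rho-1|$, so that $|Z|\le C(1+\sqrt\rho)e_0$. By \eqref{Deviations} and $\mu/\eps\le a$, the function $\chi Z$ satisfies \eqref{KornEq} with
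\[
|R_i|\le C(1+|\sqrt\rho-1|)\,e,\qquad e=(\chi+|\chi'|)\frac{\sqrt{\rho\Gamma}}\eps+(a\chi+|\chi'|)\,e_0 .
\]
Let $\alpha=\|e\|_{L^2_{t,x}}$, and let $\eta$ be the norm of $\sqrt\rho-1$ in $L^2([T,T'+1]\times\T)$. By \eqref{TwoBounds},
\begin{equation}\label{AlphaEta}
\alpha^2\le C(a[\cU]+\cB),\qquad\eta^2\le C([\cU]+\cB).
\end{equation}
Each $R_i$ is the sum of a function of $L^2$ norm at most $C\alpha$ and of a function of $L^1$ norm at most $C\alpha\eta$. By Lemma \ref{Korn}, $\chi Z$ has a decomposition with the same bounds, in $L^2$ and weak $L^1$. The integral of $\min\{|Z'|^2,1\}$ is at most twice the weak $L^1$ quasi-norm of $Z'$, for any function $Z'$. Therefore
\[
\int_J\!\int\min\{|Z|^2,1\}\dd x\dd t\le C(\alpha^2+\alpha\eta).
\]
Where $1/2\le\rho\le2$, we have $\rho|u-\xi|^2\le C\min\{|Z|^2,1\}$. Elsewhere $\sqrt\rho\le C|\sqrt\rho-1|$, and $|u-\xi|^4\le2\Gamma$ gives $\rho|u-\xi|^2\le C|\sqrt\rho-1|\sqrt{\rho\Gamma}$. With \eqref{AlphaEta} and Young's inequality, we conclude that
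\[
[\cU]\le C(\alpha^2+\alpha\eta)\le\Big(\frac14+C\sqrt a\Big)[\cU]+C\cB .
\]
For small $a_0$ this gives $[\cU]\le C\cB$, and \eqref{TwoBounds} ends the proof.
\end{proof}

\begin{proof} (of Theorem \ref{Transition}, statement 3)\\
The constants may now depend on $\eps$ and $a$. By \eqref{SmallXi} and \eqref{HThm}, the quantities $\cE$, $H_\rho$ and $\int_t^{t+1}\cD$ are bounded for $t\ge t_1$. As $\Gamma\le C(D+1)$, Lemma \ref{Window} with $\ell=0$ shows that $\cN$ is integrable on $[t_1,+\infty[$.

A direct computation gives
\[
\cE=H(f|M_\xi)+\Psi(|\xi|),\qquad\Psi(s):=\frac{s^2}{2\sigma}-\Lambda\Big(\frac s\sigma\Big),\qquad
\Psi'(s)=\frac s{\sigma^2}\Big(\sigma-\kappa\Big(\frac s\sigma\Big)\Big).
\]
By Lemma \ref{Kappa}, the zeros of $\Psi'$ on $[0,+\infty[$ are $0$ and $y_*$, and both are simple. By Pinsker's inequality and \eqref{LocLSI},
\[
\sigma|\Psi'(|\xi|)|=|\xi-\ave{\omega M_\xi}|\le\|f-M_\xi\|_{L^1}\le C\sqrt\cN .
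\]
Thus $\Psi'(|\xi|)^2$ is integrable in time. It is also Lipschitz, since $F$ is bounded, so it tends to $0$. By continuity, $|\xi(t)|$ converges to some $s_\infty\in\{0,y_*\}$. Put $\ell=\Psi(s_\infty)$. This zero of $\Psi'$ being simple, for large $t$ we have $|\Psi(|\xi|)-\ell|\le C\Psi'(|\xi|)^2$, and therefore $|\cE-\ell|\le C\cN$.

We apply Lemma \ref{Window} with this $\ell$ and let $T'\to+\infty$. For large $T$,
\[
\int_{T+1}^{+\infty}\cN\dd t\le C\int_T^{T+1}\cN\dd t ,
\]
so $\int_T^{+\infty}\cN\dd t$ decays exponentially. By \eqref{Deviations}, $|\xi'|\le C\sqrt\cN$. Hence $\xi(t)$ converges exponentially fast to some $y$, with $|y|=s_\infty$. Lemma \ref{FreeEnergy} gives
\[
\cE(t)-\ell\le\int_{t-1}^t(\cE-\ell+C\,\cU)\le C\int_{t-1}^{+\infty}\cN .
\]
We conclude by observing that $H(f|M_y)\le\cE-\ell+C|\xi-y|$.
\end{proof}

\appendix

\section{Global smooth solutions}

\begin{proof} (of Proposition \ref{Cauchy})\\
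We use the usual iteration, cf.\ \cite{BDM}. Let $f^0=\fin$, and let $f^{k+1}$ solve the linear equation obtained by taking in $Q$ the mean velocity $u^k$ of $f^k$. We have $|u^k|\le1$, so $|\Div_\omega(Pu^k)|\le d-1$. By the maximum principle, all the iterates take their values on $[0,T]$ in a fixed compact subset of $]0,+\infty[$.

Denote by $\|\cdot\|_m$ the norm of $L^2_\omega H^m_x$. Moser's composition and product inequalities give $\|f^{k+1}u^k\|_m\le C(\|f^{k+1}\|_m+\|f^k\|_m)$, with $C$ independent of $k$. The divergence in $\omega$ is absorbed by the diffusion, and we get
\[
\ddt\|f^{k+1}\|_m^2\le C(\|f^{k+1}\|_m^2+\|f^k\|_m^2).
\]
The same inequality holds, with $m=0$, for the differences of consecutive iterates. Hence the sequence is bounded in every $\|\cdot\|_m$ and converges in $C([0,T];L^2)$, for any $T$. The estimate on differences also gives uniqueness. The smoothness in $(t,\omega)$ follows by parabolic regularity on the sphere, treating $\omega\cdot\nabla_xf$ as a source.
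\end{proof}

\section{A space-time Korn inequality}\label{AppKorn}

\begin{proof} (of Lemma \ref{Korn})\\
A dilation of time does not change the operator norms under consideration, so we may take $\eps=1$. The symbol $A(\tau,k)$ of $\cA_1$ is injective for $(\tau,k)\ne0$. Indeed, suppose that $A(\tau,k)(n,m)=0$. If $k\ne0$, the inequality $|(k\otimes m)^\circ|^2\ge\frac12|k|^2|m|^2$ gives $m=0$, and the second component then gives $n=0$. If $k=0$, the first two components give $\tau n=0$ and $\tau m=0$.

Let $L(\tau,k)$ be the left inverse $(A^*A)^{-1}A^*$, multiplied by a smooth function vanishing near $0$ and equal to $1$ outside the unit ball. It is a symbol of order $-1$ on $\R^{1+d}$. We define $K_0,K_1,K_2$ by removing the mean in $x$ and then applying the multipliers associated with $L$, $L\partial_t$ and $L\,\Div$. The representation formula and the $L^2$ bounds follow by Fourier transform.

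A symbol of order $0$ has a Calder\'on--Zygmund kernel, rapidly decreasing at infinity, and it defines an operator of weak type $(1,1)$ on $\R^{1+d}$, cf.\ \cite[Chapters I and VI]{St}. We split the kernel into a part supported in the ball of radius $1/4$ and an integrable part. The weak type bound for the first part is local, so it transfers to $\R\times\T$. The periodization of the second part is integrable on $\R\times\T$. Finally, removing the mean in $x$ is bounded on $L^1$.
\end{proof}

\section{Energy estimates for the averaged system}\label{AppAve}

\begin{proof} (of Proposition \ref{LimitProp})\\
We write $\iint$ for the integral over $\G\times\T$, and we start with two observations.

First, the Fej\'er means in $x$ commute with $S(g)$ and converge in $L^2_tH^1_x$ and in $L^4_{t,g,x}$. Since $\Sigma(w)\in L^2$ and $\Sigma(w)w\in L^{4/3}$, the energy identities below are justified by writing them for the Fej\'er means and passing to the limit. This use of the $L^4$ bound is classical, see e.g.\ \cite{HR}.

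Second, if $W\in H^1$ and the velocity component $z$ of $S(g)W$ belongs to $L^4(\G\times\T)$, then
\begin{equation}\label{Cancel}
\iint(z\otimes z):(\nabla z)^\circ=-\Big(\frac12+\frac1d\Big)\iint|z|^2\Div\,z=0 .
\end{equation}
It is enough to check this for trigonometric polynomials. The first equality is an integration by parts. For the second one, any smooth solution $(n,z)$ of the acoustic system satisfies
\[
\frac{\mathrm d}{\mathrm d\tau}\int\Big(n|z|^2+\frac{n^3}{3d}\Big)=-\int|z|^2\Div\,z ,
\]
and the derivative of a bounded function has zero time average.

1. Let $\tilde V$ be another weak solution with $\tilde V(0)=V(0)$. Put $W=\tilde V-V$ and $z=\tilde w-w$. For any vector field $\phi$,
\begin{align}\label{Expand}
(d+2)\{\Sigma(w):\nabla\phi-\Sigma(w)w\cdot\phi\}={}&-(\nabla w)^\circ:(\nabla\phi)^\circ-(d-1)|w|^2w\cdot\phi\nonumber\\
&+d\,(w\otimes w):(\nabla\phi)^\circ+(\nabla w)^\circ:(w\otimes\phi).
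\end{align}
We subtract these expressions for $\tilde w$ and $w$, with $\phi=z$. On average over $\G$, half of the energy of each acoustic mode lies in the velocity, so $\iint|(\nabla z)^\circ|^2\ge c\|\nabla W\|^2$. The term in $|w|^2w$ has a good sign, by monotonicity. In the second line of \eqref{Expand}, the terms cubic in $z$ vanish by \eqref{Cancel}. After an integration by parts in the term containing $\nabla w$, we are left with
\[
\ddt\|W\|^2+c\|\nabla W\|^2\le2a_+\|W\|^2+C\iint|w||z||\nabla z| .
\]
If $s>d/2$, the last integral is at most $C\|V\|_{H^s}\|W\|\|W\|_{H^1}$. If $d=2$, Ladyzhenskaya's inequality bounds it by $C\|V\|^{1/2}\|V\|_{H^1}^{1/2}\|W\|^{1/2}\|W\|_{H^1}^{3/2}$. In both cases Young's and Gronwall's inequalities give $W=0$.

2. Write $V=(0,v)+W$, where $(0,v)=\int_\G S(g)V\dd g$. This decomposition is orthogonal and $\Div\,v=0$. Accordingly $w=v+z$, where $z$ is a gradient, $\int_\G z\dd g=0$, and $v,z\in L^4$. The derivative of $\frac12\|W\|^2$ is the right hand side of \eqref{AveTT} with $\phi=z$. The integral of the first line of \eqref{Expand} is
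\[
-\iint|(\nabla z)^\circ|^2-(d-1)\iint(|w|^2w-|v|^2v)\cdot(w-v)\le0 .
\]
We claim that the second line has zero integral. The terms linear in $z$ have zero average over $\G$, and the cubic ones vanish by \eqref{Cancel}. Since $\nabla z$ is symmetric and $\Div\,v=0$, the quadratic ones are combinations of
\[
\int(v\otimes z):(\nabla z)^\circ=-\frac1d\int(v\cdot z)\,\Div\,z,\qquad
\int(\nabla v)^\circ:(z\otimes z)=-\int(v\cdot z)\,\Div\,z .
\]
Applying \eqref{Cancel} to $z+v$ and to $z-v$, and subtracting, gives $\iint(v\cdot z)\,\Div\,z=0$. This proves the claim.

Therefore $\ddt\|W\|^2\le2a_+\|W\|^2$, and $W(0)=0$ implies $W=0$. We now take $\Phi=(0,\phi)$ in \eqref{AveTT}, with $\Div\,\phi=0$. By the expansion of $\Div\,\Sigma(v)+\Sigma(v)v$ given after \eqref{TT}, we obtain the weak formulation of \eqref{ITT}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACIT} K. Adachi, N. Chikami, M. Ikeda, K. Taniguchi, Global existence and asymptotic stability of the ordered state for the Malthusian Toner--Tu model, arXiv:2612.09482.

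\bibitem{BGL} C. Bardos, F. Golse, C. D. Levermore, Fluid dynamic limits of kinetic equations II, Comm. Pure Appl. Math. 46 (1993).

\bibitem{BDG} E. Bertin, M. Droz, G. Gr\'egoire, Boltzmann and hydrodynamic description for self-propelled particles, Phys. Rev. E 74 (2006).

\bibitem{BC13} M. Bostan, J. A. Carrillo, Asymptotic fixed-speed reduced dynamics for kinetic equations in swarming, Math. Models Methods Appl. Sci. 23 (2013).

\bibitem{BC17} M. Bostan, J. A. Carrillo, Reduced fluid models for self-propelled particles interacting through alignment, arXiv:1701.03560.

\bibitem{BF} E. Bouin, A. Frouvelle, Quantitative stability of constant equilibria in a non-linear alignment model of self-propelled particles, arXiv:2604.05927.

\bibitem{BDM} M. Briant, A. Diez, S. Merino-Aceituno, Cauchy theory for general Vicsek models in collective dynamics and mean-field limit approximations, arXiv:2004.00883.

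\bibitem{CTL} L. Chen, J. Toner, C. F. Lee, Critical phenomenon of the order-disorder transition in incompressible active fluids, New J. Phys. 17 (2015).

\bibitem{CE} D. Cordero-Erausquin, Sur le transport de mesures p\'eriodiques, C. R. Acad. Sci. Paris S\'er. I 329 (1999).

\bibitem{DFL} P. Degond, A. Frouvelle, J.-G. Liu, Phase transitions, hysteresis, and hyperbolicity for self-organized alignment dynamics, Arch. Ration. Mech. Anal. 216 (2015).

\bibitem{DM} P. Degond, S. Motsch, Continuum limit of self-driven particles with orientation interaction, Math. Models Methods Appl. Sci. 18 (2008).

\bibitem{DV} L. Desvillettes, C. Villani, On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation, Invent. Math. 159 (2005).

\bibitem{FMMT} F. D. C. Farrell, M. C. Marchetti, D. Marenduzzo, J. Tailleur, Pattern formation in self-propelled particles with density-dependent motility, Phys. Rev. Lett. 108 (2012).

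\bibitem{FL} A. Frouvelle, J.-G. Liu, Dynamics in a kinetic model of oriented particles with phase transition, SIAM J. Math. Anal. 44 (2012).

\bibitem{GKPP} J. D. Gibbon, K. V. Kiran, N. B. Padhan, R. Pandit, An analytical and computational study of the incompressible Toner--Tu equations, Physica D 444 (2023).

\bibitem{GSR} F. Golse, L. Saint-Raymond, The Navier--Stokes limit of the Boltzmann equation for bounded collision kernels, Invent. Math. 155 (2004).

\bibitem{HR} K. W. Hajduk, J. C. Robinson, Energy equality for the 3D critical convective Brinkman--Forchheimer equations, J. Differential Equations 263 (2017).

\bibitem{HS} R. Holley, D. Stroock, Logarithmic Sobolev inequalities and stochastic Ising models, J. Statist. Phys. 46 (1987).

\bibitem{JXZ} N. Jiang, L. Xiong, T.-F. Zhang, Hydrodynamic limits of the kinetic self-organized models, SIAM J. Math. Anal. 48 (2016).

\bibitem{LM} P.-L. Lions, N. Masmoudi, Incompressible limit for a viscous compressible fluid, J. Math. Pures Appl. 77 (1998).

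\bibitem{Lu} J. Lu, A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics, arXiv:2605.01933.

\bibitem{MSW} S. Merino-Aceituno, C. Schmeiser, R. Winter, Stability of equilibria of the spatially inhomogeneous Vicsek-BGK equation across a bifurcation, arXiv:2404.00347.

\bibitem{MW} C. E. Mueller, F. B. Weissler, Hypercontractivity for the heat semigroup for ultraspherical polynomials and on the $n$-sphere, J. Funct. Anal. 48 (1982).

\bibitem{OV} F. Otto, C. Villani, Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality, J. Funct. Anal. 173 (2000).

\bibitem{PNBCG} A. Peshkov, S. Ngo, E. Bertin, H. Chat\'e, F. Ginelli, Continuous theory of active matter systems with metric-free interactions, Phys. Rev. Lett. 109 (2012).

\bibitem{Sch} S. Schochet, Fast singular limits of hyperbolic PDEs, J. Differential Equations 114 (1994).

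\bibitem{St} E. M. Stein, Harmonic Analysis, Princeton University Press, 1993.

\bibitem{TT} J. Toner, Y. Tu, Long-range order in a two-dimensional dynamical XY model: how birds fly together, Phys. Rev. Lett. 75 (1995).

\bibitem{V} T. Vicsek, A. Czir\'ok, E. Ben-Jacob, I. Cohen, O. Shochet, Novel type of phase transition in a system of self-driven particles, Phys. Rev. Lett. 75 (1995).

\bibitem{W} F. B. Weissler, Logarithmic Sobolev inequalities and hypercontractive estimates on the circle, J. Funct. Anal. 37 (1980).

\end{thebibliography}

\end{document}
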